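# Legendrian contact homology without negative degrees is concentrated in degree zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Casals and Simons proved that the Legendrian contact dg algebra of the rainbow closure of a positive braid has no higher homology. We prove this for every Legendrian link in $\mathbb R^3$ whose contact homology vanishes in negative degrees. We also prove vanishing theorems for the classical versions of the algebra, in which the base point variables are central. The same method proves the formality and 2-Calabi–Yau conjectures of Kaplan and Schedler for multiplicative preprojective algebras.

## 1. Introduction

Let $\Lambda=\Lambda_1\cup\dots\cup\Lambda_r\subset(\mathbb R^3,\xi_{\rm st})$ be a Legendrian link with a $\mathbb Z$-valued Maslov potential $\mu$. Orient it so that strands of even potential point to the right. Let $\mathcal A(\Lambda)$ be its fully non-commutative Chekanov–Eliashberg dg algebra over $\mathbb Z$, with one base point $t_v$ per component.

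For a commutative ring $K$ and $q\in(K^\times)^r$, let $\mathcal C_q(\Lambda)$ be obtained from $\mathcal A(\Lambda)\otimes K$ by setting $t_v=q_v$. For $K=\mathbb F_2$ this is Chekanov's original algebra [Che]. For $K=\mathbb Z[q_1^{\pm1},\dots,q_r^{\pm1}]$ it is the algebra of Etnyre–Ng–Sabloff [ENS].

Call $\Lambda$ *non-negative* if, after a Legendrian isotopy, all its Reeb chords have degree $\ge0$.

### Previous results

* Casals and Simons [CS] proved that $H_{>0}(\mathcal A(\Lambda))=0$ for rainbow closures of positive braids. They identify the algebra with a Cohn localization of a free algebra.
* Lekili [Lek] proved the analogous vanishing with central coefficients, over any field and for all $q$, for the links attached to Kodaira fibres. In $\mathbb R^3$ these are the rainbow closures of $\sigma_1^3$, $\sigma_1^4$, $(\sigma_1\sigma_2)^3$ and the plumbing links of affine type $D$ and $E$.
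* The algebras of plumbing links are dg multiplicative preprojective algebras [EtL]. Kaplan and Schedler [KS, Conjectures 1.1 and 1.3] conjectured that, for every connected non-Dynkin quiver, these have homology only in degree zero and that this homology is 2-Calabi–Yau. They proved this for quivers containing a cycle, and [Lek] proves it for affine trees.

### New results

**Theorem A.** *Let $\Lambda$ be any Legendrian link with a Maslov potential, and let $K$ be $\mathbb Z$ or a field. If $H_i(\mathcal A(\Lambda)\otimes K)=0$ for all $i<0$, then*
$$H_i(\mathcal A(\Lambda)\otimes K)=0\qquad\text{for all }i>0.$$
*Moreover, $H_0$ is torsion-free if $K=\mathbb Z$. If $K$ is a field, $H_0$ is quasi-free, so it is hereditary and $HH_i=0$ for $i\geq2$.*

Theorem A applies to all non-negative links. Besides rainbow closures, these include the $(-1)$-closures of all positive braids containing a half twist [CN]. They also include knots that are not positive braid closures even smoothly, such as Chekanov's non-fibred $5_2$ knot with chords in degrees $0$ and $1$. The hypothesis cannot be dropped (Example 1).

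Define a symmetric form on $\mathbb Z^r$, with coordinate vectors $\mathbf 1_v$, by
$$(\mathbf 1_v,\mathbf 1_v)=1-tb(\Lambda_v),\qquad(\mathbf 1_v,\mathbf 1_w)=-\operatorname{lk}(\Lambda_v,\Lambda_w)\quad(v\ne w).$$
It is even, because $tb$ is odd when the rotation number is zero. The *linking graph* joins $v$ and $w$ when their linking number is nonzero.

**Theorem B.** *Let $\Lambda$ be non-negative and let $K$ be any commutative ring. Then $H_{>0}(\mathcal C_q(\Lambda))=0$ in each of the following cases.*

1. *The parameter $q$ is arbitrary, and no $\alpha\in\mathbb N^r$ has $(\alpha,\alpha)=2$. This includes every non-negative knot with $tb\neq-1$.*
2. *We have $q=(-1,\dots,-1)$, every component has a graded normal ruling, and there is no connected component of the linking graph on which the form is positive definite.*

The components of a rainbow closure are rainbow closures, so they have graded rulings and $tb=2g-1$. Hence (1) covers all rainbow closures without an unknotted component. Case (2) covers all rainbow closures with connected linking graph, except links of unknots whose linking numbers form an ADE diagram.

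Some exception is needed. For the unknot, $\mathcal C_{-1}=K\langle x\rangle$ with $|x|=1$ and zero differential. For $q\ne(-1,\dots,-1)$, I do not settle general links outside case (1).

**Theorem C.** *Let $Q$ be a finite connected non-Dynkin quiver, $\Bbbk$ a field and $q\in(\Bbbk^\times)^{Q_0}$. The dg multiplicative preprojective algebra of $(Q,q)$ has homology only in degree zero, and the multiplicative preprojective algebra $\Pi^q(Q)$ is 2-Calabi–Yau.*

### Method

The proofs start from a bimodule form of Sabloff duality [Sa]. Dualities of this kind are known in several settings [G, Leg, Chen, MS]. We need them for links, in every characteristic and with non-commuting base points, so we prove them directly. The flags we use are a universal version of Morse complex sequences [HR].

Duality forces Hochschild dimension at most one, which gives Theorem A. Theorems B and C need a further step: in the 2-Calabi–Yau situation, higher homology forces the existence of a finite-dimensional projective module.

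Gradings are homological and the Koszul sign rule is used. A complex is *connective* if $H_{<0}=0$. The symbol $\Bbbk$ denotes a field.

## 2. The plat model

### 2.1 The algebras

By invariance we may assume that $\Lambda$ has a plat front, with $n$ left cusps, then $m$ crossings, then $n$ right cusps. Its crossings may have negative degree.

*Stage* $s$, for $0\le s\le m$, is a vertical line after the first $s$ crossings. Number the strands there $1,\dots,2n$ from the top, with potentials $\mu_s(j)$. The $s$-th crossing exchanges strands $k=k_s$ and $k+1$.

Put a base point at each right cusp. The dg algebra then has the following description ([Si]; with signs, [NRSSZ, §§6–7]). Its generators are $c_s$ of degree $\mu_{s-1}(k)-\mu_{s-1}(k+1)$, $x_i$ of degree $1$, and $t_i^{\pm1}$ of degree $0$. After inverting some $t_i$ if necessary,
$$\partial c_s=a^{s-1}_{k,k+1},\qquad \partial x_i=t_i+a^m_{2i-1,2i}.$$
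The elements $a^s_{ij}$, $i<j$, are defined recursively. We have $a^0_{2i-1,2i}=1$, and the other $a^0_{ij}$ vanish. Writing $a=a^{s-1}$ and $c=c_s$, for $i<k$ and $j>k+1$,
$$
\begin{gathered}
a^s_{ik}=a_{i,k+1}+a_{ik}c,\qquad a^s_{i,k+1}=a_{ik},\qquad a^s_{k,k+1}=0,\\
a^s_{kj}=a_{k+1,j},\qquad a^s_{k+1,j}=a_{kj}-(-1)^{|c|}c\,a_{k+1,j}.
\end{gathered}
$$
The other entries are unchanged.

**Example 1.** Take $n=m=2$, $k_1=k_2=2$ and $\mu_0=(3,2,0,-1)$. This is a Hopf link with $|c_1|=2=-|c_2|$. We have $\partial c_1=\partial c_2=0$, $\partial x_1=t_1+1+c_1c_2$ and $\partial x_2=t_2+1+c_2c_1$. The dg map to $\mathbb Z[c_1]$ that kills $c_2,x_1,x_2$ and sends $t_i$ to $-1$ shows that $H_{2j}\ne0$ for all $j>0$.

We treat two dg algebras $E$ at once, each containing a semisimple subalgebra $S$.

* **Case I.** $E=A$ is the above algebra over $\Bbbk$, and $S=\Bbbk$. All strands have the same *colour*, whose idempotent is $1$.
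* **Case II.** $E=\Gamma$ is the path algebra version of $\mathcal C_q$ over $\Bbbk$. Strands are coloured by their components, and $S=\prod_v\Bbbk\epsilon_v$. A generator, or an element $a^s_{ij}$, lies in $\epsilon_u\Gamma\epsilon_w$, where $u$ and $w$ are the colours of its upper and lower strands (for $c_s$, at stage $s-1$). Constants are multiplied by the relevant idempotent. On $\Lambda_v$, one $t_i$ is set to $q_v^{\pm1}$ and the others to $1$.

Let $J=E\otimes_SE$, $\Omega^1=\ker(J\to E)$ and $\delta a=1\otimes a-a\otimes1$. As a graded bimodule, $\Omega^1$ has one summand $E\epsilon_u\otimes\epsilon_wE$, generated by $\delta g$, for each generator $g\in\epsilon_uE\epsilon_w$. In Case I this includes $g=t_i$. The differential is triangular, so $\Omega^1$ and $J$ compute derived functors.

In Case I let $\Omega=\Omega^1/(\delta t_1,\dots,\delta t_n)$. In Case II let $\Omega=\Omega^1$. In both cases $\Omega$ has the same kind of basis, consisting of the $\delta c_s$ and $\delta x_i$.

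### 2.2 A contractible module with many bases

Let $V=\bigoplus_{j=1}^{2n}e^0_jE$ be a graded right module in which $|e^0_j|=-\mu_0(j)$, and $e_j^0E$ is a shift of $\epsilon_vE$ for the colour $v$ of strand $j$. Define further bases as follows.

* For $1\le s\le m$, put $e^s_k=e^{s-1}_{k+1}+e^{s-1}_kc_s$ and $e^s_{k+1}=e^{s-1}_k$.
* For $s=m+1$, put $e^{m+1}_{2i}=e^m_{2i}+e^m_{2i-1}x_i$ for all $i$, and $\mu_{m+1}=\mu_m$.

The remaining basis vectors are unchanged at each step. Define the differential of $V$ by the case $s=0$ of
$$de^s_j=-\sum_{i<j}(-1)^{\mu_s(i)}e^s_i\,a^s_{ij}.\tag{1}$$
Then $V$ is a direct sum of $n$ contractible blocks of rank two.

Formula (1) holds for all $s\le m$, by induction. Indeed, omitting the index $s-1$,
$$d(e_{k+1}+e_kc)=-\sum_{i<k}(-1)^{\mu(i)}e_i(a_{i,k+1}+a_{ik}c),$$
because the two terms involving $e_k$ cancel. For $j>k+1$, substitute $e_k=e^s_{k+1}$ and $e_{k+1}=e^s_k-e^s_{k+1}c$ in $de_j$. The other cases are immediate. The same computation gives
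$$de^{m+1}_{2i}\equiv\pm e^{m+1}_{2i-1}t_i\pmod{e^{m+1}_1,\dots,e^{m+1}_{2i-2}}.\tag{2}$$

## 3. Duality

For a dg $E$-bimodule $M$, put $M_v=\epsilon_vM\epsilon_v$ and
$$\mathfrak g(M)=\operatorname{Hom}_E(V,V\otimes_EM)=V\otimes_EM\otimes_EV^\vee .$$
In any of our bases, its elements are matrices with entries in $M$. We omit $M$ from the notation when possible. By (1), the following are subcomplexes of $\mathfrak g$.

* For $0\le s\le m$, $\mathfrak b_s$ consists of the upper triangular matrices in the basis $e^s$.
* For $1\le s\le m$, $\mathfrak p_s$ and $\mathfrak u_s$ consist of the block upper triangular and strictly block upper triangular matrices in the basis $e^s$. Here $\{k_s,k_s+1\}$ is the only block of size greater than one.
* $\mathfrak p_{m+1}$ and $\mathfrak u_{m+1}$ are defined likewise, with blocks $\{2i-1,2i\}$.
* $\mathfrak p_0=\mathfrak g$ and $\mathfrak u_0=0$.

The basis $e^{s-1}$ gives the same $\mathfrak p_s$ and $\mathfrak u_s$. In particular $\mathfrak b_s\subset\mathfrak p_s\cap\mathfrak p_{s+1}$. Put $\mathfrak l=\mathfrak p_{m+1}/\mathfrak u_{m+1}$.

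The complex $\mathfrak g$ is acyclic because $V$ is contractible. By (2), the rank two subquotients of $V$ at the right cusps are contractible. Hence $\mathfrak u_{m+1}$ and $\mathfrak l$ are acyclic too.

The entries $(2i,2i-1)$ in the basis $e^0$ form a subcomplex of $\mathfrak g/\mathfrak b_0$. The quotient by this subcomplex is a sum of acyclic $2\times2$ blocks. Thus
$$M^L[1]\xrightarrow{\ \simeq\ }\mathfrak g/\mathfrak b_0,\tag{3}$$
where $M^L$ has one summand $M_v$ for each left cusp of colour $v$, and $[1]$ raises degrees by one.

### The trace pairing

Evaluation of $V^\vee$ on $V$ gives a natural chain map
$$\langle\ ,\ \rangle:\mathfrak g(M)\otimes\mathfrak g(M')\to M\otimes_{E^e}M'.$$
It does not depend on a basis. In any basis it has the form $\langle\xi,\eta\rangle=\sum\pm\,\xi_{ij}\otimes\eta_{ji}$. Hence $\langle\mathfrak p_s,\mathfrak u_s\rangle=0$, and upper triangular matrices pair to zero with strictly upper triangular ones.

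Let $\sigma_s\in\mathfrak g(J)$ be the map $V\to V\otimes_SE$ given by $e^s_ja\mapsto e^s_j\otimes a$. It lifts $\mathrm{id}_V$. Therefore
$$\theta_s=\sigma_{s-1}-\sigma_s,\qquad \kappa_s=d\sigma_s$$
lie in $\mathfrak g(\Omega^1)$. We use the same symbols for their images in $\mathfrak g(\Omega)$. Evaluating on the basis $e^s$ gives
$$\theta_s=e^{s-1}_k\otimes\delta c_s\otimes(e^{s-1}_{k+1})^\vee=e^s_{k+1}\otimes\delta c_s\otimes(e^s_k)^\vee\quad(1\le s\le m),$$
$$\theta_{m+1}=\sum_ie^m_{2i-1}\otimes\delta x_i\otimes(e^m_{2i})^\vee.\tag{4}$$
Up to sign, the entries of $\kappa_s$ are obtained by applying $\delta$ to the matrix of $d$ in the basis $e^s$. The $a^0_{ij}$ are constants, $a^s_{k,k+1}=0$, and $\delta t_i=0$ in $\Omega$. So
$$\kappa_s\in\mathfrak u_s(\Omega)\quad(0\le s\le m+1),\qquad d\theta_s=\kappa_{s-1}-\kappa_s.\tag{5}$$

### The comparison complex

Define
$$\widetilde W=\Big(\bigoplus_{s=0}^{m+1}\iota_s\mathfrak p_s\Big)\Big/\big(\iota_sy-\iota_{s+1}y:\ y\in\mathfrak b_s,\ 0\le s\le m\big),\qquad W=\widetilde W/\iota_{m+1}\mathfrak u_{m+1},$$
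where $\iota_s$ labels the $s$-th summand.

The sum map $\Sigma:\widetilde W\to\mathfrak g$ is split by $\iota_0$. Put $W^\circ=\ker\Sigma\cong\widetilde W/\iota_0\mathfrak g$. Since $\mathfrak g$ and $\mathfrak u_{m+1}$ are acyclic, $W^\circ\to W$ is a quasi-isomorphism.

**Proposition 2.** *The formula $\Psi(\iota_s\eta)=\langle\eta,\theta_1+\dots+\theta_s\rangle$ defines an isomorphism of complexes $W^\circ\to M\otimes_{E^e}\Omega$.*

*Proof.* By (4), $\theta_{s+1}$ is strictly upper triangular in the basis $e^s$. It therefore pairs to zero with $\mathfrak b_s$, so $\Psi$ is well defined on $\widetilde W$. It is a chain map because $d(\theta_1+\dots+\theta_s)=-\kappa_s$ pairs to zero with $\mathfrak p_s$. It kills $\iota_0\mathfrak g$.

Filter $\widetilde W/\iota_0\mathfrak g$ by the images of the summands of index at most $s$. The successive quotients are $\mathfrak p_s/\mathfrak b_{s-1}$. Filter $\Omega$ by adding $\delta c_1,\dots,\delta c_m$ in turn, and then all the $\delta x_i$.

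On the $s$-th quotient, $\Psi$ induces $\langle-,\theta_s\rangle$. For $s\le m$ this sends the $(k+1,k)$ entry $y$ to $\pm y\otimes\delta c_s$. For $s=m+1$ it sends the $(2i,2i-1)$ entries $y_i$ to $\sum\pm y_i\otimes\delta x_i$. These maps are bijective. ∎

Let $\mathcal D=\operatorname{Hom}_{E^e}(\Omega,M)$. Each $D\in\mathcal D$ induces a map $D_*:\mathfrak g(\Omega)\to\mathfrak g(M)$. Put $N_s=\{D_*\theta_s:D\in\mathcal D\}$.

By (4), for $1\le s\le m$ the space $N_s$ is the $(k+1,k)$ entry in the basis $e^s$, so $\mathfrak p_s=N_s\oplus\mathfrak b_s$. The space $N_{m+1}$ consists of the entries $(2i-1,2i)$, and we regard it as a subcomplex of $\mathfrak l$. Choose a graded complement $N_0$ to $\mathfrak b_0$ in $\mathfrak g$. Eliminating $\mathfrak b_0,\dots,\mathfrak b_m$ in turn gives a decomposition of graded vector spaces
$$W=\iota_0N_0\oplus\dots\oplus\iota_mN_m\oplus\iota_{m+1}\mathfrak l.\tag{6}$$

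**Proposition 3.** *The map $\Phi(D)=\sum_{s=1}^{m+1}\iota_sD_*\theta_s$ is an injective chain map $\mathcal D\to W$ with image $\bigoplus_{s\ge1}\iota_sN_s$. Its cokernel $Z$ fits into an exact sequence of complexes*
$$0\to\mathfrak l/N_{m+1}\to Z\to\mathfrak g/\mathfrak b_0\to0.\tag{7}$$

*Proof.* By (5),
$$d\Phi(D)-\Phi(dD)=(-1)^{|D|}\sum_{s=1}^{m+1}\iota_s(D_*\kappa_{s-1}-D_*\kappa_s).$$
The sum telescopes, because $D_*\kappa_s\in\mathfrak b_s$ for $s\le m$. Its end terms vanish, because $\kappa_0=0$ and $D_*\kappa_{m+1}\in\mathfrak u_{m+1}$.

The values of $D$ on the basis of $\Omega$ are arbitrary, so (6) gives injectivity and the description of the image.

Finally, the chain map $\iota_0:\mathfrak g\to W/(\operatorname{im}\Phi+\iota_{m+1}\mathfrak l)$ kills $\mathfrak b_0$, since $\iota_{s-1}\mathfrak b_{s-1}\subset\iota_sN_s+\iota_s\mathfrak b_s$ for $1\le s\le m$. By (6), it identifies the target with $\mathfrak g/\mathfrak b_0$. ∎

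## 4. Proof of Theorem A

Let $E$ be any connective dg algebra over $\Bbbk$, and let $\Pi=H_0(E)$. The truncation $E'=\tau_{\ge0}E$ is a quasi-isomorphic subalgebra that maps onto $\Pi$. Through it, we regard $\Pi$-bimodules as objects of the derived category of $E$-bimodules.

Represent $\Pi\otimes^{\mathbf L}_{E'}\Pi$ by a complex $P$ of projective $\Pi$-bimodules in degrees $\ge0$. By adjunction, for every $\Pi$-bimodule $M$,
$$HH^i(E,M)=H^i\operatorname{Hom}_{\Pi^e}(P,M),\qquad HH_i(E,M)=H_i(M\otimes_{\Pi^e}P).$$

**Lemma 4.** *We have $H_0(P)=\Pi$ and $H_1(P)=0$. If $H_j(P)=0$ for all $j\ge2$, then $H_{>0}(E)=0$.*

*Proof.* Let $I=\ker(E'\to\Pi)$, whose homology is $H_{>0}(E)$. The triangle $\Pi\otimes^{\mathbf L}_{E'}I\to\Pi\to P$ gives the first claim. If $j\ge1$ is minimal with $H_j(E)\ne0$, it also gives
$$H_{j+1}(P)\cong H_j(\Pi\otimes^{\mathbf L}_{E'}I)\cong H_j(E)\neq0.\qquad∎$$

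**Lemma 5.** *Let $C$ be a complex of free modules over a commutative noetherian ring $K$. Suppose $H_{>0}(C\otimes\Bbbk)=0$ for every field $\Bbbk$ over $K$. Then $H_{>0}(C\otimes N)=0$ for every $K$-module $N$.*

*Proof.* The conclusion is preserved by extensions and filtered colimits, so it suffices to treat $N=K/\mathfrak q$ with $\mathfrak q$ prime. Take a maximal counterexample $\mathfrak q$. For $f\notin\mathfrak q$, the conclusion holds for $K/(\mathfrak q,f)$, by a prime filtration. So $f$ acts injectively on $H_i(C/\mathfrak qC)$ for $i\ge0$. Hence this module embeds in $H_i(C\otimes\operatorname{Frac}(K/\mathfrak q))$, which is zero for $i>0$. This is a contradiction. ∎

*Proof of Theorem A.* First let $K=\Bbbk$ be a field and write $\mathcal A=\mathcal A(\Lambda)\otimes\Bbbk$. We may assume $H_*(\mathcal A)\neq0$.

Each extra base point changes the algebra by a free product with $\Bbbk[t^{\pm1}]$; see [NR] or [CN, Remark 3.1]. So we may take $A=\mathcal A*\Bbbk[F]$ with $F$ a free group. Split $\mathcal A=\Bbbk\oplus\bar{\mathcal A}$ as a complex. Then $A$ is the sum of $\Bbbk$ and the alternating tensor products of $\bar{\mathcal A}$ and the augmentation ideal of $\Bbbk[F]$. Thus $A$ is connective.

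The dg algebra $\mathcal A$ is a retract of $A$. Quasi-freeness is a lifting property [CQ], so it passes to retracts. It therefore suffices to treat $A$.

The bimodule $\Omega^1$ is connective, since as a complex it is a summand of $A\otimes A$. So is its quotient $\Omega$ by the free bimodule on the $\delta t_i$. Let $M$ be a dg bimodule with homology only in degree zero. Then $M\otimes_{A^e}\Omega$ is connective. By Proposition 2, $W$ is connective, and hence so is $W/\iota_{m+1}\mathfrak l$.

Let $\Omega_c\subset\Omega^1$ be the dg sub-bimodule generated by the $\delta c_s$. It also embeds in $\Omega$. By (6) and Proposition 3, $\Phi$ induces an exact sequence
$$0\to\operatorname{Hom}_{A^e}(\Omega_c,M)\to W/\iota_{m+1}\mathfrak l\to\mathfrak g/\mathfrak b_0\to0 .$$
By (3), the last term has homology only in degree one. So the first term is connective.

In $\Omega^1/\Omega_c$ we have $d(\delta x_i)=\delta t_i$, so this quotient is contractible. Hence $\operatorname{Hom}_{A^e}(\Omega^1,M)$ is connective, and
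$$HH^i(A,M)=H_{1-i}\operatorname{Hom}_{A^e}(\Omega^1,M)=0\qquad(i\ge2).\tag{8}$$

For $j\ge2$, take $M$ to be an injective $\Pi$-bimodule containing $H_j(P)$. Then
$$0=HH^j(A,M)=\operatorname{Hom}_{\Pi^e}(H_j(P),M),$$
so $H_j(P)=0$. Lemma 4 gives $H_{>0}(A)=0$. Now (8) says that $HH^2(\Pi,-)=0$, which means that $\Pi$ is quasi-free.

Let $K=\mathbb Z$. By universal coefficients, $\mathcal A(\Lambda)\otimes\Bbbk$ is connective for every field $\Bbbk$. The field case and Lemma 5 give the vanishing. Since $H_1(\mathcal A(\Lambda)\otimes\mathbb F_p)=0$, the group $H_0(\mathcal A(\Lambda))$ has no $p$-torsion. ∎

## 5. Duality with central coefficients

**Proposition 6.** *In Case II there are isomorphisms $HH^i(\Gamma,M)\cong HH_{2-i}(\Gamma,M)$, natural in the dg bimodule $M$.*

*Proof.* Put $M_S=\bigoplus_vM_v$. It is identified with both $M\otimes_{\Gamma^e}J$ and $\operatorname{Hom}_{\Gamma^e}(J,M)$. The inclusion $\Omega\subset J$ induces maps
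$$b:M\otimes_{\Gamma^e}\Omega\to M_S,\qquad\rho:M_S\to\mathcal D,$$
and we have $H_j(\operatorname{Cone}b)=HH_j$ and $H_j(\operatorname{Cone}\rho)=HH^{1-j}$.

*Step 1: Hochschild homology.* Define $\tau:\widetilde W\to M_S$ by $\tau(\iota_s\eta)=\langle\eta,\sigma_s\rangle$. It is a well-defined chain map for the same reasons as $\Psi$.

For $f\in M_v$ and a strand $j$ of colour $v$ at stage $s$, put
$$\Delta^s_j(f)=(-1)^{|f||e^s_j|}\,e^s_j\otimes f\otimes(e^s_j)^\vee.$$
Then $f_*\sigma_s$ is the sum of the $\Delta^s_j(f)$ over all such strands, and
$$\tau(\iota_s\Delta^s_j(f))=(-1)^{\mu_s(j)}f.\tag{9}$$
Also, $\tau\iota_s$ kills the entries that are off-diagonal in the basis $e^s$. So $\tau$ is surjective and descends to $W$ and to $Z$.

Since $\theta_1+\dots+\theta_s=\sigma_0-\sigma_s$, we have $b\Psi=\langle\Sigma(-),\sigma_0\rangle-\tau$. Thus $b\Psi=-\tau$ on $W^\circ$, and Proposition 2 gives
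$$H_j(\ker\tau|_W)\cong HH_{j+1}(\Gamma,M).$$
It remains to construct a natural quasi-isomorphism $\operatorname{Cone}\rho\to\ker\tau|_W$.

*Step 2: the map.* Consider a diagonal $2\times2$ block of $\mathfrak g$ in the basis $e^0$, or of $\mathfrak l$ in the basis $e^{m+1}$. Because the $t_i$ are now scalars, each such block has the form $\operatorname{End}(U)\otimes M_v$, where $U$ is a two-dimensional acyclic complex.

Let $h\in\operatorname{End}(U)$ be the contraction. It is strictly lower triangular and satisfies $dh=1$. Write $h_i$ for it at the $i$-th left cusp and $h_i'$ at the $i$-th right cusp. For $f\in M_v$, sum over the cusps of colour $v$ to define
$$G(f)=\iota_0\sum h_i\otimes f-\iota_{m+1}\sum h'_i\otimes f\ \in\ \ker\tau|_W .$$
Then
$$dG(f)+G(df)=\iota_0f_*\sigma_0-\iota_{m+1}f_*\sigma_{m+1}=\sum_{s=1}^{m+1}\iota_sf_*(\sigma_{s-1}-\sigma_s)=\Phi\rho(f).$$
The middle equality holds because $f_*\sigma_s\in\mathfrak b_s$ for $s\le m$. So $(\Phi,G)$ is a chain map $\operatorname{Cone}\rho\to\ker\tau|_W$. Dividing both sides by $\mathcal D$, we must show that $G:M_S[1]\to\ker\tau|_Z$ is a quasi-isomorphism.

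*Step 3: $Z$ computes the homology of $\Lambda$.* Let $M^R$ have one summand $M_v$ for each right cusp of colour $v$. The blockwise supertrace $\mathfrak l/N_{m+1}\to M^R$ is onto. Its kernel is spanned by the elements $h'_i\otimes f$ and $1\otimes f$ of each block, so it is acyclic.

Divide $Z$ by this kernel. Then pass to the preimage of $M^L[1]\subset\mathfrak g/\mathfrak b_0$ under (7). By (3), the result is a quasi-isomorphic complex
$$Z'=M^L[1]\oplus M^R,$$
whose first summand consists of the elements $\iota_0(h_i\otimes f)$. Apart from the differential of $M$, its differential sends $\iota_0(h_i\otimes f)$ to the class of $\iota_0(\Delta^0_{2i-1}(f)+\Delta^0_{2i}(f))$.

Suppose a strand has position $j$ at stage $s-1$ and $j'$ at stage $s$, with $j'=j$ when $s=m+1$. The change of basis formulas give
$$\Delta^{s-1}_j(f)-\Delta^s_{j'}(f)\in N_s .$$
Indeed, the difference is zero or has a single entry, equal to $\pm fc_s$, $\pm c_sf$, $\pm fx_i$ or $\pm x_if$, in the position given by (4).

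Hence in $Z$ a diagonal entry can be moved along its strand to the right cusp where the strand ends. By (9), it contributes $(-1)^\mu f$ there. The two strands leaving a left cusp have potentials of opposite parity.

Therefore $Z'$ is the cellular chain complex of $\Lambda$, with coefficients $M_v$ on $\Lambda_v$. The vertices are the right cusps, and the edges are the coherently oriented arcs through the left cusps. The map $\tau$ is the augmentation, and $G$ is the inclusion of the fundamental classes. Each $\Lambda_v$ is a circle, so $G$ is a quasi-isomorphism onto the kernel of the augmentation. ∎

## 6. Higher homology produces a finite-dimensional projective

In this section $\Bbbk$ is algebraically closed and modules are left modules. For a $\Pi$-bimodule $M$, write $M^\Pi=\{y\in M: ay=ya\text{ for all }a\in\Pi\}$. The next result is an analogue of the fact that a closed surface with $\pi_2\neq0$ has finite fundamental group.

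**Proposition 7.** *Let $\Pi$ be a $\Bbbk$-algebra. Let $P$ be a complex of projective bimodules in degrees $\ge0$, with $H_0(P)=\Pi$ and $H_1(P)=0$. Suppose that $H_2(M\otimes_{\Pi^e}P)\cong M^\Pi$, naturally in $M$. If $H_2(P)\ne0$, then there is an idempotent $e\neq0$ with $\dim\Pi e<\infty$.*

*Proof.* For a module $Y$, put
$$F(Y)=H_2(P\otimes_\Pi Y)\cong(Y\otimes_\Bbbk\Pi)^\Pi .$$
The second description shows that $F$ is left exact. The terms $P_2\to P_1\to P_0$ begin a projective resolution of the right module $\Pi$, so $H_1(P\otimes_\Pi Y)=0$ for all $Y$. Hence $F$ is exact.

Write an element of $F(Y)$ as $\sum y_j\otimes a_j$ with the $a_j$ linearly independent. The identity $\sum ay_j\otimes a_j=\sum y_j\otimes a_ja$ shows that the $y_j$ span a submodule. So $F(Y)$ is the union of the $F(Y_0)$ over the finite-dimensional submodules $Y_0\subset Y$.

Since $F(\Pi)=H_2(P)\ne0$, it follows that $F(T)\neq0$ for some finite-dimensional simple module $T$. Choose $0\ne z\in T$, and let $\pi:\Pi\to T$ be the map $a\mapsto az$. By exactness $F(\pi)$ is onto, hence nonzero. So $\pi$ is nonzero on some finite-dimensional left ideal $Y_0$. Since $T$ is simple, there is $a\in Y_0$ with $az=z$.

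Right multiplication by $a$ is an endomorphism of the module $\Pi$ of finite rank. By Fitting's lemma, $\Pi a^N$ is a direct summand of $\Pi$ for large $N$. It is finite-dimensional, and it is nonzero because $a^Nz=z$. ∎

The following Perron–Frobenius fact is standard.

**Lemma 8.** *Let $C$ be a real symmetric matrix, possibly infinite, with non-positive off-diagonal entries and connected graph. Suppose that $p\ge0$ is finitely supported, $Cp\ge0$ and $Cp\neq0$. Then $C$ is finite and positive definite.*

*Proof.* If $p_i=0$, then $(Cp)_i\geq0$ forces $p$ to vanish at all neighbours of $i$. By connectedness, all $p_i$ are therefore positive, so $C$ is finite. Positive definiteness follows from
$$x^{\mathsf T}Cx=\sum_i\frac{(Cp)_i}{p_i}x_i^2-\sum_{i<j}C_{ij}p_ip_j\Big(\frac{x_i}{p_i}-\frac{x_j}{p_j}\Big)^2.\qquad∎$$

Now suppose that $\Pi$ has orthogonal idempotents $\epsilon_1,\dots,\epsilon_r$ with sum $1$. Write $[X]=(\dim\epsilon_vX)_v$. Suppose there is an even symmetric form on $\mathbb Z^r$ such that, for all finite-dimensional modules $X$ and $Y$,
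$$([X],[Y])=\dim\operatorname{Hom}(X,Y)+\dim\operatorname{Hom}(Y,X)-\dim\operatorname{Ext}^1(X,Y).\tag{10}$$

For non-isomorphic simple modules, $([T],[T'])=-\dim\operatorname{Ext}^1(T,T')\le0$. Join $T$ and $T'$ when this number is nonzero. The connected components of the resulting graph, on the isomorphism classes of finite-dimensional simples, are called *blocks*. Different blocks are orthogonal. Call a block *definite* if it is finite and its Gram matrix is positive definite.

**Lemma 9.** *If (10) holds and $\Pi$ has a nonzero finite-dimensional projective module $X$, then there is a definite block. Every $T$ in a definite block has $([T],[T])=2$.*

*Proof.* By (10), $([X],[T])\ge0$ for all simples $T$, with strict inequality when $T$ is a quotient of $X$. Apply Lemma 8 to the block of such a quotient, with $p$ the multiplicities of the composition factors of $X$ in that block. In a definite block, $([T],[T])=2-\dim\operatorname{Ext}^1(T,T)$ is positive and even, so it equals $2$. ∎

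## 7. Proof of Theorem B

Apply Lemma 5 over $\mathbb Z[q_1^{\pm1},\dots,q_r^{\pm1}]$ in case (1), and over $\mathbb Z$ in case (2). This reduces us to a field $\Bbbk$, which we may take to be algebraically closed. Since $\Lambda$ is non-negative, $\mathcal C_q$ is connective.

*Reduction to $\Gamma$.* If some $\epsilon_v$ is a boundary in $\Gamma$, then $1$ is a boundary in $\mathcal C_q$, and there is nothing to prove. Otherwise, split $\Gamma=S\oplus\bar\Gamma$ as a complex of $S$-bimodules. Multiplication gives a chain map
$$\Bbbk\ \oplus\bigoplus_{l\ge1}\ \bigoplus_{w_j\ne u_{j+1}}\epsilon_{u_1}\bar\Gamma\epsilon_{w_1}\otimes\dots\otimes\epsilon_{u_l}\bar\Gamma\epsilon_{w_l}\longrightarrow\mathcal C_q .$$
Every word factors uniquely into maximal composable subwords. So this map is unitriangular with respect to word length, and is an isomorphism. It follows that $\Gamma$ is connective, and that it suffices to prove $H_{>0}(\Gamma)=0$.

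*The Euler form.* Let $\Pi=H_0(\Gamma)$ and let $P$ be as in §4. For finite-dimensional modules $X$ and $Y$, put $M=\operatorname{Hom}_\Bbbk(X,Y)$.

By Lemma 4, $P\otimes_\Pi X$ begins a projective resolution of $X$. So $HH^0(\Gamma,M)=\operatorname{Hom}_\Pi(X,Y)$ and $HH^1(\Gamma,M)=\operatorname{Ext}^1_\Pi(X,Y)$. By Proposition 6, $HH^2(\Gamma,M)=M/[\Pi,M]$, which is dual to $\operatorname{Hom}_\Pi(Y,X)$, and the higher groups vanish.

On the other hand, the basis of $\Omega$ shows that the Euler characteristic of $HH^*(\Gamma,M)$ is
$$\sum_v\dim\epsilon_vM\epsilon_v-\sum_{u,w}\ \sum_{g\in\epsilon_u\Gamma\epsilon_w}(-1)^{|g|}\dim\epsilon_uM\epsilon_w ,$$
where $g$ runs over the generators. The sign $(-1)^{|g|}$ is the sign of the corresponding crossing in the Lagrangian projection. So the signed count of generators in $\epsilon_u\Gamma\epsilon_w$ is $tb(\Lambda_u)$ if $u=w$, and $\operatorname{lk}(\Lambda_u,\Lambda_w)$ otherwise. This proves (10) for the form of §1.

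*Conclusion.* Suppose $H_{>0}(\Gamma)\ne0$. By Proposition 6, $H_j(P)=HH^{2-j}(\Gamma,\Pi^e)=0$ for $j>2$. So $H_2(P)\ne0$ by Lemma 4. Proposition 6 also supplies the natural isomorphism required in Proposition 7. That proposition and Lemma 9 give a definite block $\mathcal B$, and a simple $T\in\mathcal B$ with $([T],[T])=2$. This contradicts the hypothesis in case (1).

In case (2), we use Leverson's theorem [Lev]: a knot with a graded normal ruling has a graded augmentation to any field, and it sends $t$ to $-1$. Killing the idempotents other than $\epsilon_v$ maps $\Gamma$ onto $\mathcal C_{-1}(\Lambda_v)$. So for each $v$ there is a one-dimensional $\Pi$-module $T_v$ with $[T_v]=\mathbf 1_v$.

Since $([T],[T])\ne0$, we have $([T],\mathbf 1_v)\neq0$ for some $v$. Hence $T_v\in\mathcal B$, and then $T_w\in\mathcal B$ for every $w$ in the same component of the linking graph. The form is therefore positive definite on that component, a contradiction. ∎

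**Remark.** In case (2) no $\epsilon_v$ is a boundary, so the proof shows that $\Gamma$ itself has homology only in degree zero. By the surgery formula [BEE, EL], the same holds for the wrapped Floer cohomology of the cocores in the Weinstein manifold obtained by attaching handles to $B^4$ along $\Lambda$.

## 8. Proof of Theorem C

By [KS] we may assume that $Q$ is a tree. We may also take $\Bbbk$ to be algebraically closed. Let $L$ be the path algebra of the double $\bar Q$, with all the elements $1+aa^*$ inverted. Put
$$R=\prod_{a\in Q_1}(1+aa^*)(1+a^*a)^{-1}-\sum_vq_v\epsilon_v,\qquad\Pi=\Pi^q(Q)=L/(R).$$
The dg version adjoins to $L$ a loop of degree one at each vertex $v$, with differential $\epsilon_vR$.

The bimodule $\Omega^1$ of $L$ over its vertex subalgebra has basis $\delta a$, $a\in\bar Q_1$. So the complex $P$ of §4 is the three-term complex $P_2\to P_1\to P_0$ of [CBS, Lemma 3.1]. Let $(\ ,\ )$ now be the Cartan form of $Q$, with reflections $s_v\alpha=\alpha-(\alpha,\mathbf 1_v)\mathbf 1_v$. We use four published facts.

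* **(a)** The cokernel of the dual map $P_1^\vee\to P_2^\vee$ is $\Pi$ [CBS, Lemma 3.5]. Hence $H_2(M\otimes_{\Pi^e}P)\cong M^\Pi$, naturally in $M$.
* **(b)** Formula (10) holds [CBS, Theorem 1.6].
* **(c)** Suppose $q_v\ne1$, and put $q'_w=q_v^{-(\mathbf 1_v,\mathbf 1_w)}q_w$. Then there is an equivalence between the representations of $\Pi^q(Q)$ and $\Pi^{q'}(Q)$ that acts on dimension vectors by $s_v$ [CBS, Theorem 1.7].
* **(d)** If $P$ is a resolution of $\Pi$, then $\Pi$ is 2-Calabi–Yau [KS, §3].

By (d) and Lemma 4, it suffices to show that $H_2(P)=0$. Suppose not. By (a) and Proposition 7, there is an idempotent $e$ with $0<\dim\Pi e<\infty$.

*Reduction to a finite field.* The algebra $\Pi$ is the filtered colimit of the algebras $\Pi_K$ defined by the same presentation over finitely generated subrings $K\subset\Bbbk$ containing all $q_v^{\pm1}$. Choose a basis $y_1=e,y_2,\dots,y_d$ of $\Pi e$. Finitely many equations state that $e^2=e$, that $y_ie=y_i$, and how each algebra generator acts on each $y_i$. These equations hold for lifts to some $\Pi_K$.

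Then $\Pi_Ke$ is a nonzero finitely generated $K$-module. By Nakayama's lemma it stays nonzero modulo some maximal ideal of $K$, and the residue field $\mathbb F$ is finite. So, for some parameter in $(\mathbb F^\times)^{Q_0}$, the algebra over $\bar{\mathbb F}$ has a nonzero finite-dimensional projective. By (b) and Lemma 9, it has a definite block.

*A finite set stable under reflections.* For each $q'\in(\mathbb F^\times)^{Q_0}$ and each definite block $\mathcal B$ of $\Pi^{q'}(Q)$ over $\bar{\mathbb F}$, let $L_{\mathcal B}\subset\mathbb Z^{Q_0}$ be the lattice spanned by the dimension vectors of its simples.

For fixed $q'$, these lattices are nonzero, positive definite and mutually orthogonal. So there are at most $|Q_0|$ of them. There are only finitely many $q'$. Hence the set $\mathcal R$ of all vectors $\alpha$ with $(\alpha,\alpha)=2$ that lie in one of these lattices is finite.

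The set $\mathcal R$ is stable under every $s_v$. If $q'_v\ne1$, this follows from (c), since an equivalence preserves blocks. If $q'_v=1$, there is a simple module of dimension vector $\mathbf 1_v$. Then $\mathbf 1_v$ either lies in $L_{\mathcal B}$ or is orthogonal to it, and in both cases $s_vL_{\mathcal B}=L_{\mathcal B}$.

By Lemma 9, $\mathcal R$ contains a vector $\alpha\ge0$. Choose one with the largest coordinate sum. Then $(\alpha,\mathbf 1_v)\ge0$ for all $v$, since otherwise $s_v\alpha$ would be larger. As $(\alpha,\alpha)=2$, Lemma 8 shows that the Cartan matrix of $Q$ is positive definite. So $Q$ is Dynkin, a contradiction. ∎

## References

[BEE] F. Bourgeois, T. Ekholm, Y. Eliashberg, *Effect of Legendrian surgery*, Geom. Topol. 16 (2012).

[CBS] W. Crawley-Boevey, P. Shaw, *Multiplicative preprojective algebras, middle convolution and the Deligne–Simpson problem*, Adv. Math. 201 (2006).

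[Che] Y. Chekanov, *Differential algebra of Legendrian links*, Invent. Math. 150 (2002).

[Chen] Z. Chen, *$A_\infty$ Sabloff duality via the LSFT algebra*, arXiv:2410.20523.

[CN] R. Casals, L. Ng, *Braid loops with infinite monodromy on the Legendrian contact DGA*, J. Topol. 15 (2022).

[CQ] J. Cuntz, D. Quillen, *Algebra extensions and nonsingularity*, J. Amer. Math. Soc. 8 (1995).

[CS] R. Casals, A. Simons, *Vanishing of higher Legendrian homology for rainbow closures*, arXiv:2608.24844.

[EL] T. Ekholm, Y. Lekili, *Duality between Lagrangian and Legendrian invariants*, Geom. Topol. 27 (2023).

[ENS] J. Etnyre, L. Ng, J. Sabloff, *Invariants of Legendrian knots and coherent orientations*, J. Symplectic Geom. 1 (2002).

[EtL] T. Etgü, Y. Lekili, *Fukaya categories of plumbings and multiplicative preprojective algebras*, Quantum Topol. 10 (2019).

[G] S. Ganatra, *Symplectic cohomology and duality for the wrapped Fukaya category*, arXiv:1304.7312.

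[HR] M. B. Henry, D. Rutherford, *Ruling polynomials and augmentations over finite fields*, J. Topol. 8 (2015).

[KS] D. Kaplan, T. Schedler, *Multiplicative preprojective algebras are 2-Calabi–Yau*, Algebra Number Theory 17 (2023).

[Leg] N. Legout, *Calabi–Yau structure on the Chekanov–Eliashberg algebra of a Legendrian sphere*, Algebr. Geom. Topol. 25 (2025).

[Lek] Y. Lekili, *Kodaira fibres and wrapped Floer cohomology*, arXiv:2609.23884.

[Lev] C. Leverson, *Augmentations and rulings of Legendrian knots*, J. Symplectic Geom. 14 (2016).

[MS] J. Ma, J. Sabloff, *Weak relative Calabi–Yau structures for Legendrian contact homology*, arXiv:2509.02485.

[NR] L. Ng, D. Rutherford, *Satellites of Legendrian knots and representations of the Chekanov–Eliashberg algebra*, Algebr. Geom. Topol. 13 (2013).

[NRSSZ] L. Ng, D. Rutherford, V. Shende, S. Sivek, E. Zaslow, *Augmentations are sheaves*, Geom. Topol. 24 (2020).

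[Sa] J. Sabloff, *Duality for Legendrian contact homology*, Geom. Topol. 10 (2006).

[Si] S. Sivek, *A bordered Chekanov–Eliashberg algebra*, J. Topol. 4 (2011).
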